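# A Variance Gain Inequality and Oblivious Transfer from All Nontrivial Private Inner Product Protocols

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound from below how much harder a sum becomes to predict with each new summand. The bound holds against every efficient predictor whose side information is computationally differentially private (CDP).

We combine this inequality with a polarization argument to prove that, for every fixed $\varepsilon$, a two-party $(\varepsilon,\delta)$-CDP protocol that estimates the inner product on $\{\pm1\}^n$ with additive error $o(\sqrt n)$ implies oblivious transfer. The best previous result, due to Haitner, Mazor, Silbak, Tsfadia and Yan, required error $O(n^{1/6})$, and they left the range up to $\sqrt n$ open. Our bound is tight, since error $O(\sqrt n)$ is achievable without cryptography. It holds for small constant $\delta$, and when only one party learns the estimate. For negligible $\delta$, it suffices to achieve error $\Delta\ge1$ with probability $C_\varepsilon\Delta/\sqrt n$, which is also tight.

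As a consequence, for every statistic $\sum_i f(x_i,y_i)$ over finite alphabets, either $f$ is a sum of two local functions, or private estimation with error $o(\sqrt n)$ is equivalent to oblivious transfer.

## 1 Introduction

Alice holds $x\in\{\pm1\}^n$, Bob holds $y\in\{\pm1\}^n$, and they wish to estimate $\langle x,y\rangle$. Each party's view must be differentially private [DMNS06] in the other's input. For constant $\varepsilon>0$, a trusted curator achieves error $O(1)$, while randomized response gives a two-party protocol with error $O(\sqrt n)$. Against unbounded parties the latter is optimal [MMP+10, HMST22]. If privacy is required only against efficient parties [BNO08, MPRV09], oblivious transfer (OT) lets them emulate the curator [DKM+06, BNO08]. Could a weaker assumption than OT suffice to beat $\sqrt n$?

For the XOR of two bits, OT was shown to be necessary in [GKM+16, HMSS19], and the inner product was posed as an open case in [HMSS19]. Haitner, Mazor, Silbak and Tsfadia [HMST22] proved that error $o(\sqrt n)$ implies key agreement, provided that the estimate appears in the transcript. Key agreement does not yield OT by black-box reductions [GKM+00]. Haitner, Mazor, Silbak, Tsfadia and Yan [HMS+25] then obtained OT from protocols with error $O(n^{1/6})$, confidence $0.999$ and $\delta\le 1/(3n)$. They asked what happens for errors between $n^{1/6}$ and $\sqrt n$ [HMS+25, Section 1.2].

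We show that OT is necessary throughout this range. Thus any protocol with error $o(\sqrt n)$ can be converted into one with error $O(1)$.

The rough stage of our polarization argument draws on the analysis of polar codes by Guruswami and Velingker [GV15]. They show that adding two independent copies of a variable modulo a prime raises its normalized conditional entropy $H$ by $\Omega(H(1-H))$, whatever the side information. They first prove an inequality with the side information fixed, in a form strong enough to survive averaging. Since the gain is linear in $H(1-H)$, iterating it gives polynomially fast polarization. Our rough stage iterates such a linear gain, and our gain inequality has a similar two-step proof, both with conditional variance in place of entropy. Conditional variance is a prediction error, so it remains meaningful against efficient adversaries.

## 2 Overview of the Contribution

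Let $k$ be the security parameter. A *source* is a polynomial-time protocol without inputs in which Alice outputs $\alpha$ and Bob outputs $\beta$, both in the complex unit disc. Let $U,V$ be their views. The source has *predictability* $(\sigma_A,\sigma_B)$ if every efficient $h$ with values in the disc satisfies
$$\mathbf E\big[2\operatorname{Re}(h(U)\beta)-|h(U)|^2\big]\le\sigma_A^2+\mathrm{negl},\qquad 
\mathbf E\big[2\operatorname{Re}(h(V)\alpha)-|h(V)|^2\big]\le\sigma_B^2+\mathrm{negl}.$$

Over unbounded $h$, the suprema of the left sides are $\|\mathbf E[\beta|U]\|_2^2$ and $\|\mathbf E[\alpha|V]\|_2^2$. The views are independent given the transcript, so against unbounded predictors Cauchy–Schwarz forces $|\mathbf E\alpha\beta|\le\sigma_A\sigma_B+\mathrm{negl}$. We show that an accurate CDP protocol violates this inequality, and that a violation yields OT.

Let $\Pi$ be a protocol with inputs $x,y\in\{\pm1\}^n$. We allow its estimate to be shared: the parties end with private numbers $o_A,o_B$, either of which may be zero. For independent uniform inputs, put
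$$D=\langle x,y\rangle-o_A-o_B,\qquad \varphi(\omega)=\mathbf E\cos(\omega D).$$
Throughout,
$$v=1-\tanh^2(\varepsilon/2)\ge e^{-\varepsilon},\qquad \eta=v^2/100.$$

**Theorem 1.** *Let $\Pi$ be $(\varepsilon,\delta)$-CDP, with $e^\varepsilon\le\mathrm{poly}(k)$. Let $0<\omega\le\frac12$, $1\le m\le n$ and $t=\eta\omega^2m$. There are explicit numbers $\mu>0$ and $\sigma_A,\sigma_B\in[e^{-3t/2},1]$, and a source with predictability $(\sigma_A,\sigma_B)$ that calls $\Pi$ once, such that*
$$\operatorname{Re}\mathbf E\alpha\beta=\mu^m\varphi(\omega),\qquad 
\sigma_A\sigma_B\le\mu^m e^{-vt/3}\big(1+2\sqrt\delta\,e^{3t}\big).$$

In this source, Alice reveals a random half of her coordinates, as in [HMST22]. Bob reveals the complementary half of his after flipping a few, an idea from [HMS+25]. That work needs Alice not to notice the flips, which limits their number and hence the error that can be handled. We flip a constant fraction of the coordinates, make no attempt to conceal this, and compare rates of decay. Alice's ability to predict falls almost as fast as the correlation, and Bob's also falls at a positive rate. The product of the two therefore falls faster than the correlation. A coordinate-by-coordinate Fourier bound also underlies the information-theoretic lower bound of [MMP+10].

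**Theorem 2.** *Suppose a source has predictability $(\sigma_A,\sigma_B)$ and*
$$\operatorname{Re}\mathbf E\alpha\beta\ge(1+\gamma)\sigma_A\sigma_B,$$
*where $\sigma_A,\sigma_B,\gamma\in[1/\mathrm{poly}(k),1]$. Then OT exists. The OT protocol is uniform given these three numbers and access to the source.*

The closest earlier result is the amplification theorem of [HMSS19], which builds on [Wul09] and assumes a likelihood-ratio bound on the leakage with a constant-factor margin. We need to handle a mean-square bound and an inverse-polynomial margin. To do so we apply Arıkan's transforms [Ari09] to a secret-shared bit, in a rough stage and a fine stage as in [GX13, GV15]. The fine stage uses the repetition technique of [Mau93, HMSS19].

Together, the two theorems give our main result.

**Theorem 3.** *Let $\Pi$ be $(\varepsilon,\delta)$-CDP with $\Pr[|D|\le\Delta]\ge p$, where $\Delta\ge1$. Then OT exists in each of the following cases.*

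*(a) $\varepsilon$ is constant, $\;p\ge5000\,e^{3\varepsilon/2}\Delta/\sqrt n$, and $\delta\le(p/32)^{24e^\varepsilon}$.*

*(b) $\varepsilon=\varepsilon(k)$ is arbitrary, $\;\Delta\le e^{-3\varepsilon/2}\sqrt n/100$, $\;p\ge1-e^{-\varepsilon}/25$, and $\delta\le10^{-6}e^{-2\varepsilon}$.*

The condition on $p$ in (a) is optimal up to the constant: outputting $0$ without communicating achieves $p=\Omega(\Delta/\sqrt n)$ for $1\le\Delta\le\sqrt n$.

**Remark.** We use the usual non-uniform definitions of CDP and OT. The reduction of [HMS+25] also applies to uniform adversaries, and for growing $\varepsilon$ it needs less confidence than (b). We do not recover these two features. We have not optimized constants.

Section 3 gives the definitions and the constructions. Section 4 proves the gain inequality, analyzes polarization and deduces Theorem 3. Section 5 treats arbitrary alphabets. The appendices complete the proof of Theorem 2 using standard cryptographic techniques.

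## 3 Construction of the Protocols

**Notation.** Protocols run in probabilistic polynomial time, parties are semi-honest, and adversaries are polynomial-size circuits. The parameters $n\le\mathrm{poly}(k)$, $\varepsilon,\delta,\Delta,p$ are efficiently computable, and inequalities are required for large $k$. We treat real arithmetic and biased coins as exact, since polynomially many bits of precision cause only negligible errors.

A *test* is a sequence of functions into the unit disc that, for every polynomial $P$, polynomial-size circuits can approximate within $1/P(k)$ on all inputs. This is the meaning of "efficient $h$" above. The average of a test over efficiently samplable randomness is again a test: take polynomially many samples and fix coins that work for all inputs.

Let $U_0,V_0$ be the views in $\Pi$, including inputs and coins. The protocol is *$(\varepsilon,\delta)$-CDP* if, for every polynomial-size circuit family $C$, all large $k$, all $x$, and all $y,y'$ differing in one coordinate,
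$$\Pr[C(U_0)=1\mid x,y]\le e^\varepsilon\Pr[C(U_0)=1\mid x,y']+\delta,$$
and symmetrically for $V_0$. If $e^\varepsilon\le\mathrm{poly}(k)$ and $h$ is a test with values in $[0,b]$, then thresholding at a uniformly random level gives
$$\mathbf E[h(U_0)\mid x,y]\le e^\varepsilon\,\mathbf E[h(U_0)\mid x,y']+b\delta+\mathrm{negl}.\tag{1}$$
The test may take auxiliary inputs. The negligible term is uniform in them, because the worst choice can be hardwired.

In an OT protocol Alice has signs $a_0,a_1$ and Bob has $c\in\{0,1\}$. We use three parameters, each maximized over the remaining inputs:

- $r_A$ is the statistical distance between Alice's views for $c=0$ and $c=1$.
- $r_B$ is the statistical distance between Bob's views for the two values of $a_{1-c}$.
- $r_E$ is the probability that Bob fails to output $a_c$.

We say that *OT exists* if some protocol has negligible $r_E$ and both pairs of views are computationally indistinguishable.

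### 3.1 The Source

Define $\vartheta\in(0,\pi/4)$ by $(1-\eta)\tan\vartheta=\tan\omega$, and put $q=\sin^2\vartheta$. As $\omega\le\frac12$ and $\eta\le\frac1{100}$,
$$0.9\,\omega^2\le q\le1.25\,\omega^2<\tfrac12.\tag{2}$$

An *exchange* on two signs $x,y$ starts with a public fair coin.

- On heads, Alice sends $x$. The outputs are $\alpha=1$ and $\beta=e^{i\vartheta xy}$.
- On tails, Bob sends $z$, which is $y$ flipped with probability $\eta$. The outputs are $\alpha=e^{i\vartheta xz}$ and $\beta=1$.

Let $T$ be the transcript of the exchange. With $\mu=\sqrt{1-(2\eta-\eta^2)q}$, we have
$$\mathbf E[\alpha\beta\mid x,y]=\cos\vartheta+i(1-\eta)xy\sin\vartheta=\mu e^{i\omega xy}.\tag{3}$$

The source runs $\Pi$ on uniform inputs. For each $j\le m$, the parties then run an independent exchange on $x_j,y_j$, with transcript $T_j$ and outputs $\alpha_j,\beta_j$. For each $j>m$, Bob sends $y_j$. The final outputs are
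$$\alpha=\exp\Big(i\omega\Big(\sum_{j>m}x_jy_j-o_A\Big)\Big)\prod_{j\le m}\alpha_j,\qquad 
\beta=e^{-i\omega o_B}\prod_{j\le m}\beta_j.$$
Conditioning on the execution of $\Pi$ and applying (3) gives
$$\mathbf E\alpha\beta=\mu^m\,\mathbf Ee^{i\omega D}.\tag{4}$$

### 3.2 Channels

A *shared bit* is a sign $S=XY$, where Alice holds $X$ and Bob holds $Y$. We require each party's view to consist of its share and finite side information $I$, with the share uniform and independent of $(S,I)$. The pair $W=(S;I)$ is that party's *channel*. Writing $w=\mathbf E[S|I]$, define
$$\rho(W)=\mathbf Ew,\qquad s(W)=\mathbf Ew^2,\qquad g(W)=1-s(W)/\rho(W).$$
We call $\rho$ the *bias* and $g$ the *gap*. Both parties' channels have the same bias. All channels that we analyze have $\rho>0$ and $|w|<1$.

Two independent copies of a shared bit can be combined in two ways.

- **Minus.** Each party multiplies its two shares. The new bit is $S_1S_2$.
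- **Plus.** Each party announces the product of its two shares, which reveals $S_1S_2$. If $S_1S_2=1$, they keep the second copy. Otherwise they retry with fresh copies.

The result is again a shared bit, with side information $(I_1,I_2)$. The share of the first copy and the rejected attempts are independent of the new share, bit and side information, so we may ignore them. Each transform consumes at most four copies in expectation.

Denote the new channels by $W^-$ and $W^+$. By Bayes' rule, $w^-=w_1w_2$, and for every function $\psi$,
$$\mathbf E\psi(w^+)=\frac1{1+\rho^2}\,\mathbf E\Big[(1+w_1w_2)\,\psi\Big(\frac{w_1+w_2}{1+w_1w_2}\Big)\Big].\tag{5}$$
In particular,
$$\rho(W^-)=\rho^2,\qquad\rho(W^+)=\frac{2\rho}{1+\rho^2},\qquad g(W^-)=g+g(1-g).\tag{6}$$

### 3.3 Bhattacharyya Parameter

Let $Z(W)=\sum_\iota\sqrt{\Pr[I=\iota\mid S=1]\Pr[I=\iota\mid S=-1]}$. The statistical distance between these two conditional laws is at most $\sqrt{1-Z^2}$. Moreover,
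$$Z(W)=\frac{\mathbf E\sqrt{1-w^2}}{\sqrt{1-\rho^2}}\ge1-s(W),\qquad Z(W^+)=Z(W)^2.\tag{7}$$
The last identity holds because $W^+$ consists of two conditionally independent observations of the same bit.

## 4 Quantification of Polarization

### 4.1 Unconditional Variance Gain

We begin with a single exchange and no side information. Put
$$\kappa_A^2=1-2\eta q+0.18\,\eta vq,\qquad\kappa_B^2=1-0.99\,\eta vq.$$

**Lemma 4.** *Fix $x$, and let $y$ be a random sign of variance at least $v$. Every complex function $H$ of the transcript satisfies*
$$\mathbf E\,\big|\mathbf E[\beta H(T)\mid y]\big|^2\le\kappa_A^2\,\mathbf E|H(T)|^2.$$
*If instead $y$ is fixed and $x$ has variance at least $v$, then*
$$\mathbf E\,\big|\mathbf E[\alpha H(T)\mid x]\big|^2\le\kappa_B^2\,\mathbf E|H(T)|^2.$$

**Overview of proof.** By duality, we must show that $\beta f(y)$ has large variance given $T$ for *every* function $f$. This strengthening of the case $f=1$ is what survives conditioning. It holds because no $f$ makes $\beta f$ constant on both outcomes of the coin.

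*Proof.* For $a,b>0$, unit complex numbers $\zeta,\zeta'$, and $f_+,f_-\in\mathbb C$,
$$a|f_+-\zeta f_-|^2+b|f_+-\zeta'f_-|^2\ge\frac{|\zeta-\zeta'|^2}{1/a+1/b}\max\{|f_+|^2,|f_-|^2\}.\tag{8}$$
Indeed, if $d,d'$ are the two differences on the left, then $(\zeta'-\zeta)f_-=d-d'$ and $(\zeta'-\zeta)f_+=\zeta'd-\zeta d'$. Now apply Cauchy–Schwarz.

The map $H\mapsto\mathbf E[\beta H|y]$ is the transpose of $f\mapsto\mathbf E[\beta f|T]$, so the two have the same $L^2$ operator norm. Since $|\beta|=1$, the first claim is equivalent to
$$\mathbf E\operatorname{Var}(\beta f\mid T)\ge(1-\kappa_A^2)\,\mathbf E|f|^2\quad\text{for all } f.$$

Write $f_\pm=f(\pm1)$, $v'=\operatorname{Var}y\ge v$ and $u=4\eta(1-\eta)$. Bayes' rule gives
$$M:=\mathbf E\operatorname{Var}(y\mid z)=\frac{v'u}{v'+u-v'u},\qquad\text{so}\qquad\frac1M\le\frac1v+\frac1u.$$
On heads the transcript is independent of $y$, and on tails $\beta=1$. Hence
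$$\mathbf E\operatorname{Var}(\beta f\mid T)=\frac{v'}8\,|f_+-e^{-2i\vartheta x}f_-|^2+\frac M8\,|f_+-f_-|^2.$$
Apply (8) with $|\zeta-\zeta'|^2=4q$. The right side is at least $\mathbf E|f|^2$ times
$$\frac{qu}{2(1+2u/v)}\ge2\eta q(1-\eta)\Big(1-\frac{8\eta}v\Big)\ge2\eta q\Big(1-\frac{9\eta}v\Big)=1-\kappa_A^2.$$

For the second claim, let $f$ be a function of $x$, and let $v'=\operatorname{Var}x$. On heads $x$ is revealed, and on tails the transcript is independent of $x$. Hence
$$\mathbf E\operatorname{Var}(\alpha f\mid T)=\frac{v'}8\Big((1-\eta)|f_+-e^{-2i\vartheta y}f_-|^2+\eta|f_+-e^{2i\vartheta y}f_-|^2\Big).$$
Here $|\zeta-\zeta'|^2=16q(1-q)\ge8q$. By (8), this is at least $v\eta(1-\eta)q\,\mathbf E|f|^2\ge(1-\kappa_B^2)\mathbf E|f|^2$. ∎

### 4.2 Conditional Variance Gain

We now prove Theorem 1.

**Overview of proof.** A view may determine the other input completely, for example through a commitment, so Lemma 4 cannot be applied to the true posterior. We instead apply it to the two extreme priors allowed by privacy. This gives a pointwise inequality between efficient tests, which we average using (1).

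*Proof of Theorem 1.* The formula for the correlation follows from (4).

Write $\kappa=\kappa_A$, and let $h=h(U_0,y_{>m},T_{\le m})$ be a test on Alice's view. For $0\le j\le m$, define
$$h_j(U_0,y_{>j},T_{\le j})=\mathbf E_{T_{j+1},\dots,T_m}\Big[h\prod_{l=j+1}^m\beta_l\Big],$$
where each $T_l$ is sampled from $x_l,y_l$. Every $h_j$ is obtained from $h$ by a single efficient average. Thus the $h_j$ form one test with $j$ as an auxiliary input.

Fix $j\ge1$ and $(U_0,y_{>j},T_{<j})$, and regard $h_j$ as a function $H$ of $T_j$. For $b=\pm1$, let $\mathbf E_b$ denote expectation over an exchange on $(x_j,b)$, and put
$$Q(b)=|\mathbf E_b[\beta_jH]|^2-\kappa^2\,\mathbf E_b|H|^2,\qquad P(b)=\max\{Q(b),0\}.$$
Since $|\mathbf E_b[\beta_jH]|^2\le\mathbf E_b|H|^2\le1$, we have $0\le P(b)\le1-\kappa^2$.

A sign with odds $e^\varepsilon:1$ has variance exactly $v$. So Lemma 4 gives $Q(b)+e^\varepsilon Q(-b)\le0$ for both values of $b$. Considering the sign of $Q(-b)$, we obtain
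$$Q(b)\le P(b)-e^\varepsilon P(-b).\tag{9}$$

For fixed $b$, the quantity $P(b)$ is a test on $U_0$ with auxiliary inputs $j,y_{>j},T_{<j}$. Condition on $x$, on all $y_l$ with $l\ne j$, and on $T_{<j}$. These are jointly independent of $y_j$, and $T_{<j}$ is independent of $U_0$ given the inputs. Applying (1) and averaging gives
$$\mathbf E[P(b)\mid y_j=b]\le e^\varepsilon\,\mathbf E[P(b)\mid y_j=-b]+(1-\kappa^2)\delta+\mathrm{negl}.$$
Average over $b$ and use (9):
$$\mathbf E|h_{j-1}|^2-\kappa^2\,\mathbf E|h_j|^2=\mathbf EQ(y_j)\le(1-\kappa^2)\delta+\mathrm{negl}.$$
The terms in $\delta$ form a geometric series, so
$$\mathbf E|h_0|^2\le\kappa^{2m}\,\mathbf E|h|^2+\delta+\mathrm{negl}.$$

The remaining factor $e^{-i\omega o_B}$ of $\beta$ has modulus one and is determined by the execution of $\Pi$. Therefore
$$|\mathbf Eh\beta|=|\mathbf E[e^{-i\omega o_B}h_0]|\le\kappa^m\|h\|_2+\sqrt\delta+\mathrm{negl}.$$
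It follows that $\mathbf E[2\operatorname{Re}(h\beta)-|h|^2]\le\kappa_A^{2m}+2\sqrt\delta+\mathrm{negl}$.

The same argument applies to Bob, using the second half of Lemma 4. The leading factor of $\alpha$ also has modulus one and is determined by the execution of $\Pi$. We may thus take
$$\sigma_A^2=\min\{1,\kappa_A^{2m}+2\sqrt\delta\},\qquad\sigma_B^2=\min\{1,\kappa_B^{2m}+2\sqrt\delta\}.$$

It remains to compare the rates. Both $\kappa_A^2$ and $\kappa_B^2$ are at least $1-2\eta q$, which is at least $e^{-3\eta\omega^2}$ by (2). Hence $\sigma_A,\sigma_B\ge e^{-3t/2}$ and
$$\sigma_A\sigma_B\le(\kappa_A\kappa_B)^m\big(1+2\sqrt\delta\,e^{3t}\big).$$
Since $\mu^2\ge1-2\eta q\ge0.99$, we have $\kappa_A^2\le\mu^2(1+0.2\,\eta vq)$. Using (2) again,
$$\kappa_A\kappa_B\le\mu\, e^{-0.39\,\eta vq}\le\mu\, e^{-\eta v\omega^2/3}.\qquad∎$$

### 4.3 Rough Polarization

By (6), a minus step increases the gap by $g(1-g)$, the counterpart of the linear gain in [GV15]. It also squares the bias, so minus steps alone would cost exponentially many copies. We show that plus steps restore the bias while losing only a small *fraction* of the gap.

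Call a channel *balanced* if the measure $(1-w)\Pr[w]$ is invariant under $w\mapsto-w$. This is the symmetry condition of density evolution [RU08]. Equivalently, the conditional mean of $w$ given $|w|$ is $w^2$. A balanced channel therefore has $s=\rho$.

The second description shows that minus steps preserve balance. Plus steps preserve it by (5) and the identity
$$(1+w_1w_2)\Big(1-\frac{w_1+w_2}{1+w_1w_2}\Big)=(1-w_1)(1-w_2).$$

Call a channel *regular* if it arises from a balanced channel by randomized processing of the side information. Such processing commutes with both transforms, so they preserve regularity.

**Lemma 5.** *If $W$ is regular, then $0\le g(W)\le1$ and $g(W^+)\ge(1-3\sqrt\rho)\,g(W)$.*

*Proof.* Let $\tilde w$ be the posterior mean in the underlying balanced channel. Then $w=\mathbf E[\tilde w\mid I]$ and $\mathbf E\tilde w^2=\rho$. Thus $\rho-s=\mathbf E(\tilde w-w)^2\ge0$, and both $\mathbf E|w|$ and $\mathbf E|\tilde w|$ are at most $\sqrt\rho$.

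Put $F(a,b)=(a+b)^2/(1+ab)$. Since plus steps preserve balance, (5) gives
$$2\rho\,g(W^+)=\mathbf EF(\tilde w_1,\tilde w_2)-\mathbf EF(w_1,w_2).$$
For $|a|,|b|<1$,
$$\partial_a^2F(a,b)=\frac{2(1-b^2)^2}{(1+ab)^3}\ge\frac{2(1-|b|)^2}{1+|b|}\ge2(1-3|b|).$$
Expand $F(\cdot,\tilde w_2)$ around $w_1$. The linear term has mean zero, so independence of the copies gives
$$\mathbf EF(\tilde w_1,\tilde w_2)-\mathbf EF(w_1,\tilde w_2)\ge(1-3\sqrt\rho)(\rho-s).$$
Replacing $\tilde w_2$ by $w_2$ gives the same bound again. Add the two bounds and divide by $2\rho$. ∎

Our channels need not be regular, so we compare them with channels that are. For $0<\tau<1$, call $W$ *$\tau$-admissible* if
$$|w|\le\tau/4,\qquad0<\rho\le\tau^2/16,\qquad g\ge\tau.$$

**Lemma 6.** *If $W$ is $\tau$-admissible, there is a regular $W'$ with $g(W')=\tau/2$ and the following property. After any common sequence of transforms, $W$ has the same bias as $W'$ and at least as large a gap.*

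*Proof.* Write $W\preceq W'$ if the biases agree and $\mathbf E\psi(w)\le\mathbf E\psi(w')$ for all functions
$$\psi(w)=\frac{(a+bw)^2}{1+cw},\qquad a,b\in\mathbb R,\ |c|<1.$$
This is the $\chi^2$ form of the less-noisy order; see [MP18]. It implies $s(W)\le s(W')$.

As a function of either variable, $\psi(w_1w_2)$ has the same form as $\psi$. So does the integrand of (5), which equals
$$\frac{\big(a(1+w_1w_2)+b(w_1+w_2)\big)^2}{(1+cw_2)+(c+w_2)w_1},\qquad\text{where }|c+w_2|<1+cw_2.$$
Replacing one copy at a time shows that both transforms preserve $\preceq$.

Let $w'$ take the values $\pm\sqrt{(1-\tau/2)\rho}$ and have mean $\rho$. Given $w'$, draw $\tilde w\in\{\pm\sqrt\rho\}$ with mean $w'$, and then draw $S$ with mean $\tilde w$. The channel $(S;\tilde w)$ is balanced. Hence $W'=(S;w')$ is regular, and its gap is $\tau/2$.

Each $\psi$ is an affine function plus $(b-ac)^2w^2/(1+cw)$. Since $|w|,|w'|\le\tau/4$,
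$$\mathbf E\frac{w^2}{1+cw}\le\frac{(1-\tau)\rho}{1-\tau/4}\le\frac{(1-\tau/2)\rho}{1+\tau/4}\le\mathbf E\frac{w'^2}{1+cw'}.$$
Thus $W\preceq W'$. ∎

The parties choose their sequence of transforms adaptively. To *raise to level $r$*, they estimate the current bias by opening fresh copies. While the estimate is below $r$, they append a plus step and estimate again. An estimate is *accurate* if its error is at most $10^{-5}$. A *round* consists of raising to level $9\cdot10^{-5}$ and then appending one minus step.

**Lemma 7.** *Start from a bias in $[\rho_0,10^{-4}]$ and run $\lceil\log_{4/3}(1/\tau)\rceil$ rounds with accurate estimates. This takes $O(\log(1/(\tau\rho_0)))$ transforms and ends with a bias in $[10^{-9},10^{-4}]$. A channel that was $\tau$-admissible ends with gap at least $\frac12$.*

*Proof.* Raising ends with a bias in $[8\cdot10^{-5},2\cdot10^{-4}]$. Each plus step starts from a bias below $10^{-4}$ and multiplies it by at least $1.99$. The first round therefore has $O(\log(1/\rho_0))$ steps, and each later round has $O(1)$.

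By Lemma 6, it suffices to follow a regular channel with initial gap $\tau/2$. By Lemma 5, the plus steps of a round together multiply its gap by at least
$$1-3\cdot10^{-2}\sum_{l\ge0}1.99^{-l/2}\ge0.89.$$
The minus step then applies the increasing map $g\mapsto g(2-g)$. So a round takes $g$ to at least $\min\{4g/3,1/2\}$. ∎

### 4.4 Fine Polarization

After the rough stage, the parties append six minus steps and then raise to level $0.89$.

**Lemma 8.** *With accurate estimates, this takes $O(1)$ transforms and ends with a bias in $[0.88,0.995]$. If a party's channel had gap at least $\frac12$ after the rough stage, then the laws of its final side information given $S=1$ and $S=-1$ are at statistical distance below $10^{-9}$.*

*Proof.* Let $\rho,s$ be the parameters after the six minus steps. Then $\rho\ge10^{-9\cdot64}$, and the assumption on the gap gives $s/\rho\le2^{-64}$.

Plus steps are applied only at biases below $0.9$, and each doubles the inverse hyperbolic tangent of the bias. So their number $j$ is $O(1)$, the final bias is in the stated range, and $2^j\rho\le\operatorname{artanh}(0.995)<3$. By (7), the final channel has $1-Z\le2^js\le3\cdot2^{-64}$. The statistical distance is at most $\sqrt6\cdot2^{-32}<10^{-9}$. ∎

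The parties now have a noisy bit about which their side information says almost nothing. Appendix A turns this into the following statement.

**Lemma 9.** *There is a protocol, running in time $\mathrm{poly}(k,1/\tau,1/\rho_0)$ on independent copies of any shared bit with bias in $[\rho_0,10^{-4}]$, that uses only the shares and has $r_E\le2^{-k}$. If Alice's channel is $\tau$-admissible, then $r_A\le2^{-k}$. If Bob's is, then $r_B\le2^{-k}$.*

Appendix B deduces Theorem 2 from Lemma 9.

### 4.5 Proof of the Main Theorem

By Theorems 1 and 2, it suffices to find $\omega\in(0,\frac12]$, $m\le n$ and $\gamma\in[1/\mathrm{poly}(k),1]$ such that $t=\eta\omega^2m=O(\log k)$ and
$$\varphi(\omega)\ge(1+\gamma)\,e^{-vt/3}\big(1+2\sqrt\delta\,e^{3t}\big).\tag{10}$$

**Case (a).** Put $a=\eta v/3=v^3/300$ and $L=\lfloor\sqrt n/(2\Delta)\rfloor\ge\sqrt n/(4\Delta)$. For $0\le j<L$, let $\omega_j=j/\sqrt n\le1/(2\Delta)$. The Fejér kernel satisfies
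$$\Big|\frac1L\sum_{j<L}e^{i\omega_jD}\Big|^2=\sum_{j<L}\pi_j\cos(\omega_jD),\qquad 0\le\pi_j\le\frac2L,\quad\sum_j\pi_j=1,$$
where $\pi_0=1/L$ and $\pi_j=2(L-j)/L^2$ for $j\ge1$. It is nonnegative, and it is at least $\cos^2(1/2)\ge3/4$ when $|D|\le\Delta$. Thus $\sum_j\pi_j\varphi(\omega_j)\ge3p/4$. On the other hand,
$$8\sum_j\pi_je^{-aj^2}\le\frac{16(1+a^{-1/2})}L\le\frac{1216\,v^{-3/2}\Delta}{\sqrt n}\le\frac p4.$$
So some $j$ has $\varphi(\omega_j)\ge p/2+8e^{-aj^2}$.

As $p\ge1/\sqrt n$, Alice can estimate every $\varphi(\omega_j)$ within $p/8$ by simulating $\Pi$ on her own. Except with negligible probability, she finds and announces an index with
$$\varphi(\omega_j)\ge p/4+8e^{-aj^2}.\tag{11}$$
Necessarily $j\ge1$. Take $\omega=\omega_j$ and
$$m=\min\Big\{n,\Big\lceil\frac{\ln(32/p)}{a\omega^2}\Big\rceil\Big\}.$$
For either value of the minimum, (11) gives $\varphi(\omega)\ge8e^{-a\omega^2m}=8e^{-vt/3}$.

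Also $t\le4\ln(32/p)/v=O(\log k)$. Hence $e^{3t}\le(32/p)^{12e^\varepsilon}$, and the hypothesis on $\delta$ gives $\sqrt\delta\,e^{3t}\le1$. So (10) holds with $\gamma=1$.

This proves security for every sequence of indices satisfying (11). Taking the worst index for each $k$ shows that security also holds for the index that Alice samples.

**Case (b).** Since $\Delta\ge1$, the hypothesis gives $e^\varepsilon\le n^{1/3}$. Take $m=n$, $\omega=10/(v\sqrt n)$ and $\gamma=v/10\ge1/\mathrm{poly}(k)$. Then $t=1$ and $\omega\le\omega\Delta\le\sqrt v/10$. Consequently,
$$\varphi(\omega)\ge1-\frac{(\omega\Delta)^2}2-2(1-p)\ge1-0.085\,v\ge e^{-v/10}.$$
Moreover $2e^3\sqrt\delta\le v/10$. The right side of (10) is therefore at most $e^{v/10-v/3+v/10}\le e^{-v/10}$. This completes the proof of Theorem 3. ∎

## 5 Extension to Arbitrary Alphabets

Let $\mathcal X,\mathcal Y$ be finite sets, let $f:\mathcal X\times\mathcal Y\to\mathbb Q$, and fix $\varepsilon>0$. Call $f$ *separable* if $f(x,y)=f_1(x)+f_2(y)$.

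For separable $f$, each party can release its own sum with Laplace noise. This estimates $\sum_if(x_i,y_i)$ with error $O(1)$ and needs no assumption. For any $f$, randomized response gives error $O(\sqrt n)$. The next theorem completes the classification.

**Theorem 10.** *Suppose $f$ is not separable and $n=n(k)\to\infty$. Then OT exists if and only if some $(\varepsilon,\mathrm{negl})$-CDP protocol estimates $\sum_if(x_i,y_i)$ within $o(\sqrt n)$ with probability at least $2/3$ on every input.*

*Proof.* Given OT, secure evaluation of the Laplace mechanism achieves error $O(1)$ [DKM+06, BNO08, MPRV09].

Conversely, since $f$ is not separable, some $2\times2$ submatrix of $f$ has a nonzero mixed difference. Label its rows and columns by $\pm1$. On this submatrix,
$$f(x,y)=c_0+c_1x+c_2y+c_3xy,\qquad c_3\ne0.$$
Restrict the protocol to these letters, which preserves privacy. Say that Alice obtains the estimate $o$. Without further communication, the parties set
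$$o_A=\frac{o-c_0n-c_1\sum_ix_i}{c_3},\qquad o_B=-\frac{c_2\sum_iy_i}{c_3}.$$
Then $|D|=o(\sqrt n)$ with probability at least $2/3$. Theorem 3(a) applies, with $\Delta$ a small constant multiple of $\sqrt n$. ∎

## Appendix A. From Shared Bits to OT: Proof of Lemma 9

**Preparation.** The parties choose transforms as in Lemmas 7 and 8, and then generate $4000$ fresh copies of the final shared bit.

The $l$th estimate uses $O(l)$ copies and is inaccurate with probability at most $10^{-4}2^{-l}$. As long as the estimates are accurate, the depth is at most some $d=O(\log(1/(\tau\rho_0)))$, and each copy costs at most $4^d$ original copies in expectation. By Markov's inequality, the parties can impose a polynomial time limit such that, except with probability $2\cdot10^{-4}$, all estimates are accurate and the limit is not reached. This adds at most $4\cdot10^{-4}$ to each OT parameter.

Consider a party whose original channel is admissible. By Lemma 8, we may treat its side information as independent of the $4000$ bits. This changes its view by at most $4\cdot10^{-6}$ in statistical distance.

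**A weak OT.** We use the pairing idea of [CK88]. Group the copies into $2000$ pairs.

1. For each pair, Alice announces the product of her shares, so Bob learns $S_1S_2$. Call the pair *good* if this is $1$, and *bad* otherwise.
2. Bob picks a uniform good pair $l_c$ and a uniform bad pair $l_{1-c}$, and sends $(l_0,l_1)$. If all pairs are of one kind, he sends two distinct uniform indices.
3. For $b=0,1$, Alice sends $a_b$ times her first share in pair $l_b$. Bob multiplies the value with index $c$ by his matching share.

A pair is bad with probability $(1-\rho^2)/2\in[0.0049,0.12]$, so both kinds occur except with probability $10^{-4}$.

By symmetry among the pairs, $(l_0,l_1)$ is uniform among ordered pairs of distinct indices, independently of $c$ and of Alice's shares. In a bad pair, $S_1$ is uniform given Bob's information, so $a_{1-c}$ is hidden. In a good pair, $S_1=-1$ with probability $(1-\rho)^2/(2+2\rho^2)<0.005$.

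Hence $r_E\le1/100$. Likewise $r_A\le1/100$ if Alice's channel is admissible, and $r_B\le1/100$ if Bob's is.

**Amplification.** We apply the three reductions of [DKS99], each to independent executions of the preceding protocol.

1. Bob splits $c=c_1\oplus c_2$ at random. Alice picks a uniform sign $R$ and uses the inputs $(R,Ra_0a_1)$ and $(Ra_0,Ra_1)$. Bob multiplies the outputs. The parameters become at most $(r_A^2,2r_B,2r_E)$.
2. Alice splits each $a_b$ into a random product of two signs. Bob uses $c$ twice and multiplies the outputs. The parameters become at most $(2r_A,r_B^2,2r_E)$.
3. They run three executions on the same inputs, and Bob takes the majority. The parameters become at most $(3r_A,3r_B,3r_E^2)$.

The squares in the first two steps arise because the difference between the relevant laws has the form $\frac12(P_0-P_1)\otimes(Q_0-Q_1)$. For the bound $2r_B$ in the first step, condition on $c_1,c_2$ and the two selected messages, whose joint law does not depend on $a_{1-c}$. Then only the unselected messages change. The remaining bounds are triangle inequalities and union bounds.

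The composition uses twelve executions and sends each parameter $r$, separately, to at most $48r^2$. Starting from $r\le1/100$, after $\lceil\log_2k\rceil$ iterations we have $r\le2^{-k}$. ∎

## Appendix B. Computational Security: Proof of Theorem 2

Put $\theta=\gamma/100$, $\tau=\gamma/3$ and $\rho_0=\theta^2\sigma_A^2\sigma_B^2/2$.

After each call to the source, Alice announces a uniform $u\in\{1,i\}$ and a uniform sign $R$. She draws a sign $A$ with mean $\theta\sigma_A\operatorname{Re}(u\alpha)$. Bob draws a sign $B$ with mean $\theta\sigma_B\operatorname{Re}(\bar u\beta)$. Their shares are $RA$ and $RB$.

This is a shared bit with $S=AB$, and Alice's side information is $(U,u,A)$. Its bias is
$$\tfrac12\theta^2\sigma_A\sigma_B\operatorname{Re}\mathbf E\alpha\beta\in[\rho_0,10^{-4}].$$
The parties run the protocol of Lemma 9, which makes at most $N=\mathrm{poly}(k)$ calls. Correctness follows from that lemma.

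We prove security against Alice; the argument for Bob is symmetric. Suppose that a polynomial-size circuit distinguishes her two views with advantage at least $1/P(k)$ for infinitely many $k$, where $P$ is a polynomial. Put
$$\nu=\min\{\gamma\sigma_A^2\sigma_B^2/30,\ 1/(4NP)\}.$$
Let $\mathcal F$ consist of the disc-valued functions of $U$ computed by circuits of size $\ell$, together with their negatives. Here $\ell$ is a sufficiently large polynomial that depends on the protocol and the distinguisher.

**Simulating Bob's output.** We use the boosting argument of [TTV09, JP14]. Start with the function $b(U)=0$. While some $h\in\mathcal F\cup\{-b\}$ satisfies
$$\operatorname{Re}\mathbf E[\bar h(\beta-b)]>\nu,$$
replace $b$ by the projection of $b+\nu h$ onto the unit disc.

Each step decreases $\mathbf E|\beta-b|^2$ by at least $\nu^2$, so there are at most $\nu^{-2}$ steps. Each step reuses the circuit for $b$ and adds polynomially many gates. The final $b$ is therefore a test. The stopping condition for $h=-b$ and the predictability bound for $\bar b$ give, for large $k$,
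$$\mathbf E|b|^2\le\mathbf E\big[2\operatorname{Re}(\bar b\beta)-|b|^2\big]+2\nu\le\sigma_A^2+3\nu.$$
Since $\bar\alpha\in\mathcal F$, we also have $\operatorname{Re}\mathbf E\alpha b\ge(1+\gamma)\sigma_A\sigma_B-\nu$.

Replace $B$ by a sign $B'$ with mean $\theta\sigma_B\operatorname{Re}(\bar u\,b(U))$. Alice's channel then has $w=\theta\sigma_BA\operatorname{Re}(\bar u\,b(U))$, and so
$$|w|\le\theta,\qquad s\le(1+0.1\gamma)\rho_0,\qquad(1+0.9\gamma)\rho_0\le\rho\le\theta^2/2.$$
Its gap is at least $0.8\gamma/1.9\ge\tau$, so it is $\tau$-admissible, with bias in $[\rho_0,10^{-4}]$. By Lemma 9, Alice's two views in this simulated protocol are at statistical distance at most $2^{-k}$.

**Comparing the two protocols.** Alice's view is an efficient randomized function of the OT inputs and the $N$ independent triples $(U,u,B)$. Replace $B$ by $B'$ in one call at a time.

After the other triples and all coins are fixed, the distinguisher has the form $C_0(U,u)+B\,C_1(U,u)$ with $|C_1|\le\frac12$. Its size does not depend on $b$. One replacement changes its acceptance probability by
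$$\theta\sigma_B\,\big|\operatorname{Re}\mathbf E[\bar h(\beta-b)]\big|\le\nu,\qquad\text{where } h(U)=\mathbf E_u[u\,C_1(U,u)]\in\mathcal F.$$
The advantage in the real protocol is thus at most $2N\nu+2^{-k}<1/P(k)$ for large $k$, a contradiction. ∎
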